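\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}
\theoremstyle{definition}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{defi}[teo]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}

\title[Deterministic approximation of gas partition functions]{Deterministic polynomial-time approximation of gas partition functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider gases whose pair potential is the sum of a nonnegative and a positive definite kernel. We show that a zero-free neighborhood of the activity interval yields a deterministic fully polynomial-time approximation scheme for the partition function. This gives such a scheme for: (1) hard-sphere and Lennard-Jones gases in the continuum, throughout their zero-free regimes; (2) all finite repulsive gases with diluteness coefficient below $e$; and (3) the hard-core model up to the tree threshold, with an exponent that does not depend on the degree. The proof writes each Mayer coefficient as an average over finite clans of particles, and replaces the law of a clan by a law with polynomially many atoms.
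\end{abstract}
\maketitle

\section{Introduction}

The partition function $Z$ of a classical gas is a series of integrals of unbounded dimension, and it is nearly always estimated by Monte Carlo methods. We ask whether the randomness is needed. More precisely, we look for a \emph{fully polynomial-time approximation scheme} (FPTAS): a deterministic algorithm that returns $\log Z$ within $\eps$, in time polynomial in the size of the system and in $1/\eps$.

The standard deterministic methods are Weitz's tree recursion \cite{W} and Barvinok's interpolation \cite{B}, as implemented by Patel and Regts \cite{PR}. Both enumerate clusters of logarithmic size. They cease to be polynomial when a particle has unboundedly many possible neighbors, and this gives rise to two problems.

\begin{description}
\item[Continuum gases] For hard spheres and other repulsive gases, efficient randomized algorithms are known in wide ranges of activity \cite{MP3,KVZ,GJ}. Deterministic algorithms were given by Friedrich, G\"obel, Katzmann, Krejca and Pappik \cite{FGK} for hard constraints, and by Jenssen, Michelen and Ravichandran \cite{JMR} for stable potentials of finite range under a zero-free hypothesis. These run in quasi-polynomial time and leave open the existence of an FPTAS.

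\item[Graphs of large degree] On graphs with $n$ vertices and maximum degree $\Delta$, Weitz's algorithm for the hard-core model works up to the tree threshold $\lambda_c(\Delta)$. It takes time $(n/\eps)^{O(\log\Delta)}$, and one would like to remove $\Delta$ from the exponent.
\end{description}

The first problem is our main concern. We solve it, under the zero-free hypothesis, for potentials that are the sum of a nonnegative and a positive definite function. This classical stability criterion \cite{FR} covers repulsive potentials, hard cores with attractive tails, and the Lennard-Jones potential. The last one has infinite range, and the energy gained by inserting a single particle is unbounded. We know of no earlier FPTAS for it at any positive activity. Stable potentials with no such decomposition are not covered. Since our theorem is stated for an arbitrary space of particles, it also answers the second problem.

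The closest earlier work is the very recent paper of Yin and Zhang \cite{YZ}. They obtain degree-independent schemes for the hard-core model and other spin systems at high temperature, by deterministically compressing the terms of the tree recursion as it runs. Through the discretization of \cite{FGK}, any such result for the hard-core model also applies to hard spheres in the corresponding range. We owe the idea of repeated compression to that paper. We have consulted only its high-temperature part, and we claim no priority for the lattice statements below where they overlap with it.

We borrow the language of clans from the work of Fern\'andez, Groisman and Saglietti \cite{FGS}, which rests on the ancestor algorithm of \cite{FFG}. There the fate of a particle is decided by its \emph{clan of ancestors}, which is dominated by a free branching process. A finite clan is insensitive to a fine discretization, so discretized models inherit the behavior of the target model. Our argument has three steps, of which the second parallels this principle.

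\begin{itemize}
\item The $k$-th Taylor coefficient of $\log Z$ is an average over free clans of $k$ particles. The acceptance rule of the ancestor algorithm is replaced by a signed weight, taken from the forest formula of Brydges and Kennedy \cite{BK,AR}. The branching process need not be subcritical, because the zero-free hypothesis makes logarithmic $k$ sufficient.

\item These averages are stable under discretization of space, with a polynomially small mesh. The zero-free hypothesis is therefore needed only for the target model.

\item There are still quasi-polynomially many discrete clans, so we also discretize the law of the clan, one branch at a time. A branch acts on the rest of the clan through a vector in a Hilbert space, and the inner products of these vectors can be computed. This allows Maurey's sparsification \cite{Pi} to be carried out greedily, as in kernel herding \cite{CWS}. Attraction is absorbed into the Hilbert space by the Gaussian (sine-Gordon) representation.
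\end{itemize}

The exponents in our running times are large, and we make no attempt to optimize them. Section~\ref{sec:setup} fixes the framework, Section~\ref{sec:main} states the general results and Section~\ref{sec:apps} applies them. Clans are introduced in Section~\ref{sec:clans}, and the general results are proved in Section~\ref{sec:proofs}.

\section{The basic setup}\label{sec:setup}

\subsection{Gas models}

\begin{defi}
A \emph{gas} $(X,\nu,\chi,\psi)$ consists of a measurable space $X$ of particles, a measure $\nu$ on $X$ of mass $N=\nu(X)\in(0,\infty)$, and two symmetric measurable functions $\chi:X^2\to[0,1]$ and $\psi:X^2\to\R$. We require $\psi$ to be positive definite, meaning that every matrix $(\psi(x_i,x_j))_{i,j}$ is positive semidefinite. The gas is \emph{repulsive} if $\psi=0$.
\end{defi}

The Boltzmann factor of a pair is $\zeta=\chi e^{-\psi}$, and the partition function is
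$$
Z(z)=\sum_{m\ge0}\frac{z^m}{m!}\int_{X^m}\prod_{i<j}\zeta(x_i,x_j)\,d\nu^m .
$$
The activity is included in $\nu$, so the quantity to be computed is $Z(1)$.

\begin{defi}
Put $a=1-\chi+|\psi|$ and $\bar a(x)=\int a(x,y)\,d\nu(y)$.
\begin{enumerate}
\item[i.] The \emph{diluteness coefficient} of the gas is $\sup_x\bar a(x)$.
\item[ii.] For positive integers $\alpha$ and $B$, the gas is \emph{of class} $(\alpha,B)$ if $\bar a(x)\le\alpha$ and $\psi(x,x)\le B$ for all $x$.
\item[iii.] For $0<\rho<1$, the gas is \emph{$\rho$-zero-free} if $Z$ does not vanish on
$$\Omega_\rho=\{z\in\mathbb C:\operatorname{dist}(z,[0,1])<\rho\}.$$
\end{enumerate}
\end{defi}

For pure exclusion, the diluteness coefficient is that of \cite{FGS} with a constant size function. In class $(\alpha,B)$ we have $|\psi|\le B$ and $\sum_{i<j\le m}\psi(x_i,x_j)\ge-Bm/2$. Hence $Z$ is entire and
\begin{equation}\label{eq:growth}
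|Z(z)|\le\exp(e^{B}N|z|).
\end{equation}
The \emph{Mayer coefficients} $b_k$ are defined by $\log Z(z)=\sum_{k\ge1}b_kz^k$ near $z=0$.

\subsection{Examples of gas models}\label{sec:examples}

Call a bounded Borel function $u:\R^d\to\R$ \emph{regular} if the following hold:
\begin{itemize}
\item it is integrable;
\item it can be evaluated at a rational point within $\eta$, in time polynomial in $1/\eta$ and in the bit length of the point;
\item for some $\theta\in(0,1]$, as $h\to0$,
$$
\omega_u(h):=\int\sup_{\|y\|_\infty\le h}|u(x+y)-u(x)|\,dx=O(h^\theta).
$$
\end{itemize}

\begin{defi}
An even potential $\phi:\R^d\to(-\infty,+\infty]$ is \emph{admissible} if $e^{-\phi}-1$ is regular and $\phi\ge\psi$ for some even, regular, positive definite function $\psi$.
\end{defi}

The inverse temperature is included in $\phi$. Given a rational activity $\lambda>0$ and an integer $L$, we obtain a gas by taking $X=[0,L)^d$, $\nu=\lambda\cdot\mathrm{Leb}$, and the kernels $\psi(x-y)$ and $\chi(x-y)$, where $\chi=e^{\psi-\phi}$. Its value $Z(1)$ is the usual grand canonical partition function of $\phi$, and its class does not depend on $L$.

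Hard spheres are admissible with $\psi=0$. Attractive tails are handled by the following form of the criterion in \cite{FR}.

\begin{lema}\label{lem:LJ}
Suppose that $e^{-\phi}-1$ is regular and that, for some $c,A,r_0,\kappa>0$,
$$
\phi(x)\ge c|x|^{-d-\kappa}\ \text{ for }|x|\le r_0,\qquad
\phi(x)\ge-A|x|^{-d-\kappa}\ \text{ for }|x|>r_0 .
$$
Then $\phi$ is admissible.
\end{lema}

\begin{proof}
We may take $\kappa$ rational. Let $g(x)=(1+|x|^2)^{-(d+\kappa)/2}$, and choose a rational $A'>0$ with $\phi\ge-A'g$ on $\{|x|>r_0\}$. For rational $b\in(0,1)$ put
$$\psi(x)=2A'\bigl(b^{-d}g(x/b)-g(x)\bigr).$$
This function is regular. Since $g$ is a mixture of centered Gaussians, its Fourier transform is radially decreasing. Thus $\hat\psi(\xi)=2A'(\hat g(b\xi)-\hat g(\xi))\ge0$, and $\psi$ is positive definite.

Finally, $b^{-d}g(x/b)\le b^\kappa|x|^{-d-\kappa}$. For small $b$ this gives $\psi\le c|x|^{-d-\kappa}$ on $\{|x|\le r_0\}$ and $\psi\le-A'g$ elsewhere. So $\psi\le\phi$.
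\end{proof}

In particular, square wells and the Lennard-Jones potential $4\beta(|x|^{-12}-|x|^{-6})$ on $\R^3$ are admissible for all positive rational values of their parameters. Lattice examples appear in Section~\ref{sec:lattice}.

\subsection{Discretizations}

A gas is \emph{finite} if $X$ is finite and $\nu,\chi,\psi$ take rational values. Its \emph{size} $S$ is the number of bits in the tables of these values. Running times count bit operations, and the accuracies requested from an algorithm are reciprocals of integers larger than one.

\begin{defi}
A \emph{discretization} of $(X,\nu,\chi,\psi)$ is a finite gas $(X',\nu',\chi',\psi')$ together with a measurable map $D:X\to X'$ such that $\nu'=\nu\circ D^{-1}$. Its \emph{error} is
$$
\iint\bigl(|\chi(x,y)-\chi'(Dx,Dy)|+|\psi(x,y)-\psi'(Dx,Dy)|\bigr)\,d\nu(x)\,d\nu(y).
$$
\end{defi}

Algorithms receive only the finite gas, not the map $D$. A finite gas is a discretization of itself with error zero.

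\section{Main results}\label{sec:main}

Our first result requires no information about zeros. Direct summation would compute $b_k$ at a cost of order $|X|^k$. The theorem replaces $|X|$ by a constant in this exponential.

\begin{teo}\label{thm:coeff}
For all $\alpha$ and $B$ there are a constant $C$ and a deterministic algorithm with the following property. Given a finite gas of class $(\alpha,B)$, size $S$ and mass $N$, an integer $k$ and an accuracy $\eta$, it returns $b_k$ within $\eta$ in time
$$C^k\bigl((S+N)/\eta\bigr)^C.$$
\end{teo}

\begin{teo}\label{thm:main}
For all $\alpha$, $B$ and $\rho$ there are a constant $C$ and a deterministic algorithm with the following property. Consider a $\rho$-zero-free gas of class $(\alpha,B)$ and mass $N$. Given $\eps$ and a discretization of class $(\alpha,B)$, of size $S$ and of error at most $(\eps/(N+2))^C$, the algorithm returns $\log Z(1)$ within $\eps$ in time
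$$\bigl((S+N)/\eps\bigr)^C.$$
\end{teo}

For repulsive gases, the zero-free hypothesis follows from a bound on the diluteness coefficient alone.

\begin{cor}\label{cor:e}
Let $0<\alpha_0<e$. For finite repulsive gases with diluteness coefficient at most $\alpha_0$, one can compute $\log Z(1)$ within $\eps$ deterministically in time $((S+N)/\eps)^{C(\alpha_0)}$.
\end{cor}

The constant $e$ is optimal unless $\mathrm{NP}=\mathrm{RP}$, as explained after Theorem~\ref{thm:hc}.

\section{Applications}\label{sec:apps}

\subsection{Continuum gases}

For $\phi\ge0$, let $\Delta_\phi$ be the potential-weighted connective constant of Michelen and Perkins \cite{MP2}. It satisfies $\Delta_\phi\le\int(1-e^{-\phi})$. For general $\phi$, put $\hat C_\phi=\int(1-e^{-|\phi|})$, and let $B_\phi$ be the least constant such that $\sum_{i<j\le m}\phi(x_i-x_j)\ge-B_\phi m$ for all configurations.

\begin{teo}[Continuum gases]\label{thm:cont}
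Fix an admissible potential $\phi$ on $\R^d$ and a rational $\lambda>0$. Suppose that for some $\rho$ the gas in $[0,L)^d$ is $\rho$-zero-free for every $L$. Then its $\log Z(1)$ can be computed within $\eps$ deterministically in time $(L/\eps)^{O(1)}$. The hypothesis holds in each of the following cases:
\begin{enumerate}
\item[i.] $\phi\ge0$ and $\lambda<e/\Delta_\phi$;
\item[ii.] $\lambda<\bigl(e^{B_\phi+1}\hat C_\phi\bigr)^{-1}$.
\end{enumerate}
\end{teo}

\begin{proof}
Let $1/h$ be an integer and let $D$ round each coordinate down to $h\Z$. The grid $X'$ has $n=(L/h)^d$ points, each of mass $\lambda h^d$.

Put $\eta=h/(nL^d)$. Approximate the grid values of $\chi$ and $\psi$ within $\eta$ by symmetric rational tables, keeping the first table in $[0,1]$. Add $n\eta$ to the diagonal of the second, which makes it positive semidefinite. Call the resulting tables $\chi'$ and $\psi'$.

We have $\|(Dx-Dy)-(x-y)\|_\infty\le h$. Moreover $\omega_\chi\le C(\omega_\psi+\omega_{e^{-\phi}-1})$, because $\psi$ and $e^{-\phi}$ are bounded. Hence, for some $\theta>0$ and uniformly in $x$ and $L$,
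$$
\int\bigl(|\chi(x,y)-\chi'(Dx,Dy)|+|\psi(x,y)-\psi'(Dx,Dy)|\bigr)d\nu(y)
\le\lambda\bigl(\omega_\chi(h)+\omega_\psi(h)+3h\bigr)=O(h^\theta).
$$
For small $h$, the gas and its discretization therefore belong to a fixed class, and the error is $O(L^dh^\theta)$. Take $h$ to be a sufficiently large fixed power of $\eps/L$. The size of the discretization is then polynomial in $L/\eps$, and Theorem~\ref{thm:main} applies.

In case (i), it is proved in \cite{MP2} that the partition function does not vanish for activities in a complex neighborhood of $[0,\lambda]$ which is independent of the volume. In case (ii), Procacci and Yuhjtman \cite{PY} prove that the Mayer series converges absolutely, in every box, for complex activities of modulus less than $(e^{B_\phi+1}\hat C_\phi)^{-1}$. So there are no zeros in that disc.
\end{proof}

Case (i) includes hard spheres, and case (ii) includes the Lennard-Jones gas with no cutoff. Any enlargement of the zero-free interval enlarges the range of the algorithm. See \cite{GJ} for recent progress on the analyticity region of repulsive gases.

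\subsection{Lattice models of unbounded degree}\label{sec:lattice}

Throughout this subsection $\delta\in(0,1)$ is fixed. An FPTAS means an algorithm that runs in time $(\text{input length}/\eps)^{C(\delta)}$, with $C(\delta)$ independent of the degree.

\subsubsection{The hard-core model}

Let $\lambda_c(\Delta)=(\Delta-1)^{\Delta-1}/(\Delta-2)^\Delta$ for $\Delta\ge3$.

\begin{teo}[The hard-core model]\label{thm:hc}
There is an FPTAS for $\sum_{U\text{ independent}}\lambda^{|U|}$, valid for all $\Delta\ge3$, all graphs of maximum degree at most $\Delta$ and all rational $0<\lambda\le(1-\delta)\lambda_c(\Delta)$.
\end{teo}

\begin{proof}
Let $X$ be the vertex set and $\nu\equiv\lambda$. Let $\chi$ vanish on equal or adjacent vertices and be one elsewhere. This repulsive gas has diluteness coefficient at most $\lambda(\Delta+1)$. Since $(\Delta+1)\lambda_c(\Delta)\to e$, Corollary~\ref{cor:e} applies with $\alpha_0=(1-\delta/2)e$ once $\Delta\ge\Delta_0(\delta)$.

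For each of the finitely many other values of $\Delta$, Peters and Regts \cite{PeR} provide a complex neighborhood of $[0,(1-\delta)\lambda_c(\Delta)]$ on which the independence polynomial of every graph of maximum degree at most $\Delta$ is nonzero. So Theorem~\ref{thm:main} applies.
\end{proof}

For fixed $\Delta\ge3$ and $\lambda>\lambda_c(\Delta)$, not even a randomized scheme exists unless $\mathrm{NP}=\mathrm{RP}$ \cite{SS}. Taking $\Delta$ large, we see that the same is true in Corollary~\ref{cor:e} for every $\alpha_0>e$.

\subsubsection{The Ising model}

For a symmetric matrix $J$ with zero diagonal, let $\|J\|=\max_v\sum_u|J_{uv}|$ and
$$
\Xi=\sum_{\sigma\in\{\pm1\}^n}\exp\Bigl(\sum_{u<v}J_{uv}\sigma_u\sigma_v+\sum_vh_v\sigma_v\Bigr).
$$
The input consists of the numbers $J_{uv}$ and $e^{2h_v}$, which are assumed rational.

\begin{teo}[The Ising model]
There is an FPTAS for $\Xi$ in each of the following cases:
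\begin{enumerate}
\item[i.] $\|J\|\le1-\delta$, with arbitrary fields;
\item[ii.] $J_{uv}\ge0$ for all $u,v$, $\|J\|\le1/\delta$, and $h_v\le-\delta$ for all $v$.
\end{enumerate}
\end{teo}

\begin{proof}
After flipping spins, we may assume $h_v\le0$ in case (i) as well. Put $\beta=\lceil1/\delta\rceil$ and regard plus spins as particles. Set
$$
\nu(v)=e^{2h_v-2\sum_uJ_{uv}},\qquad\chi(u,v)=\mathbf 1_{\{u\ne v\}},\qquad\psi=4(\beta\,\mathrm{Id}-J).
$$
The matrix $\psi$ is positive semidefinite by diagonal dominance, and the class of this gas depends only on $\delta$. We have $\Xi=\exp(\sum_{u<v}J_{uv}-\sum_vh_v)Z(1)$.

Round each $\nu(v)$ down to a rational, by a factor at least $e^{-\eps/(2n)}$. This only lowers the real fields, and it changes $\log Z(1)$ by at most $\eps/2$. It remains to verify the zero-free hypothesis. The variable $z$ shifts every field by $\frac12\log z$. In case (ii), the Lee--Yang theorem \cite{LY} says that $\Xi\ne0$ when all fields have negative real part, so $Z(z)\ne0$ for $|z|<e^{2\delta}$.

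Case (i) is covered by \cite{BB}, and we give a short argument. Choose $\theta\in(0,\pi/4)$ with $\eta:=\theta-(1-\delta)\tan\theta>0$, and allow complex fields with $|\operatorname{Im}h_v|\le\eta$. Let $\Xi_v^\pm$ be the sum restricted to $\sigma_v=\pm1$. We claim that these sums are nonzero and that $\Xi_v^+/\Xi_v^-=e^{2H_v}$ with $|\operatorname{Im}H_v|\le\theta$. The claim implies $\Xi\ne0$.

We argue by induction on $n$. We have $\Xi_v^\pm=e^{\pm h_v}\Xi'(\pm1)$, where $\Xi'(t)$ is the partition function without $v$ and with fields $h_u+tJ_{uv}$. The induction hypothesis applies to that system for every real $t$, and provides numbers $H'_u(t)$. Differentiating $\log\Xi'(t)$ shows that we may take
$$
H_v=h_v+\frac12\int_{-1}^1\sum_{u\ne v}J_{uv}\tanh H_u'(t)\,dt .
$$
Since $|\operatorname{Im}\tanh(x+iy)|\le\tan|y|$ for $|y|<\pi/2$, we get $|\operatorname{Im}H_v|\le\eta+(1-\delta)\tan\theta=\theta$.

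Thus $Z\ne0$ in the sector $|\arg z|\le2\eta$. By \eqref{eq:disc} below, $Z\ne0$ also in a fixed disc about the origin. The union of the two contains some $\Omega_\rho$.
\end{proof}

\subsubsection{Proper colorings}

For bounded degree, an FPTAS is known for $q\ge2\Delta$ \cite{LSS} and also for $q\ge11\Delta/6$ \cite{CFG}, with exponents that grow with $\Delta$. The zero-free argument below adapts that of \cite{LSS} to partial colorings, so as to obtain a width independent of $\Delta$.

\begin{teo}[Proper colorings]
There is an FPTAS for the number of proper $q$-colorings, valid for all $\Delta\ge1$, all graphs of maximum degree at most $\Delta$ and all $q\ge(2+\delta)\Delta$, with $q$ given in unary.
\end{teo}

\begin{proof}
An \emph{instance} $I$ is an induced subgraph with lists $L(v)\subseteq\{1,\dots,q\}$ such that $|L(v)|\ge\deg_I(v)+q-\Delta$. We add a blank color $0$, which is always allowed and never causes a conflict. Let $P_I(t)$ be the total weight of the proper partial list colorings, where a blank vertex has weight $w_0(t)=1-t$ and a vertex of color $c\ne0$ has weight $w_c(t)=t/q$.

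For $0\le c\le q$, let $I^{v,c}$ be obtained by deleting $v$ and removing $c$ from the lists of its neighbors. Nothing is removed if $c=0$. Then $P_I=\sum_{c\in L(v)\cup\{0\}}w_cP_{I^{v,c}}$.

Fix $s\in[0,1]$. At least $q/2$ colors are always available at $v$, so $P_I(s)\ge P_{I^{v,0}}(s)/2$. It follows that $P_I(s)>0$ and $r_c:=P_{I^{v,c}}(s)/P_I(s)\le2$.

Let $\eta$ be small in terms of $\delta$, let $|t-s|\le\eta^2$, and put $\ell(I)=P_I(t)/P_I(s)$. We prove the following by induction on the number of vertices, the empty instance being trivial:
\begin{enumerate}
\item[(a)] for each $v$, $\ell(I^{v,c})=\ell(I^{v,0})e^{\xi_c}$, with $\xi_0=0$ and $|\xi_c-\xi_{c'}|\le\eta$ for all $c,c'$;
\item[(b)] $\ell(I)\ne0$.
\end{enumerate}

First suppose that (a) holds for $I$ and that (b) holds for smaller instances. Let $m(c)=w_c(s)r_c$, for $c\in L(v)\cup\{0\}$, be the marginal law of $v$ at $s$, and let $\bar\xi=\sum_cm(c)\xi_c$. With absolute implied constants,
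$$\ell(I)/\ell(I^{v,0})=\sum_cw_c(t)r_ce^{\xi_c}=1+\bar\xi+O(\eta^2),$$
which proves (b). For $c\in L(v)$, the complex marginal at $t$ is therefore
$$\tilde m(c)=m(c)(1+\xi_c-\bar\xi)+O(\eta^2/q).$$
Removing $c$ from $L(v)$ multiplies $\ell(I)$ by
\begin{equation}\label{eq:col}
\frac{1-\tilde m(c)}{1-m(c)}=\exp\bigl(-A_c(\xi_c-\bar\xi)+O(\eta^2/q)\bigr),
\qquad A_c=\frac{m(c)}{1-m(c)} .
\end{equation}
If $c\notin L(v)$, and in particular if $c=0$, the removal has no effect and we set $A_c=0$.

To prove (a), let $u_1,\dots,u_r$ be the neighbors of $v$. Form $I_i$ from $I^{v,0}$ by removing $c$ at $u_1,\dots,u_{i-1}$ and $c'$ at $u_{i+1},\dots,u_r$. By telescoping, $\ell(I^{v,c})/\ell(I^{v,c'})$ is the product over $i$ of the quotient of the factors \eqref{eq:col} for $c$ and for $c'$, taken at $u_i$ in $I_i$.

In $I_i$, at least $q-\Delta+1$ colors are always available at $u_i$. Hence $A_c,A_{c'}\in[0,1/(q-\Delta)]$. Using convexity in $(A_c,A_{c'})$ and checking the four corners, the induction hypothesis gives
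$$|A_c(\xi_c-\bar\xi)-A_{c'}(\xi_{c'}-\bar\xi)|\le\eta/(q-\Delta).$$
The product thus has a logarithm of modulus at most $\eta/(1+\delta)+O(\eta^2)\le\eta$. Taking principal logarithms proves (a).

So the polynomial $P$ of the original $n$-vertex graph with full lists has no zeros in $\Omega_{\eta^2}$. It satisfies $P(0)=1$, and $|P|\le3^n$ on that set. The number of colorings is $q^nP(1)$.

Now consider the repulsive gas of pairs $(v,c)$ with $1\le c\le q$, each of mass $1/q$. Two particles exclude each other if they have the same vertex, or adjacent vertices and the same color. Its diluteness coefficient is at most $2$, and $P(t)=(1-t)^nZ(t/(1-t))$. The $j$-th Taylor coefficient of $\log P$ is therefore
$$-\frac nj+\sum_{k=1}^j\binom{j-1}{k-1}b_k .$$
By Lemma~\ref{lem:cont} below, it suffices to know these coefficients for $j=O(\log(n/\eps))$, each within a fixed power of $\eps/n$. Theorem~\ref{thm:coeff} provides them.
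\end{proof}

\section{Free clans of ancestors}\label{sec:clans}

From now on the gas is of class $(\alpha,B)$. Unless stated otherwise, $C$ denotes constants that depend only on $\alpha$ and $B$. We write $[k]=\{1,\dots,k\}$.

\begin{defi}
\ \begin{enumerate}
\item[i.] A \emph{genealogy} of size $k$ is a nondecreasing map $p:\{2,\dots,k\}\to[k]$ with $p(j)<j$. It defines a tree with edges $\{p(j),j\}$. There are at most $4^k$ genealogies. We put $w_p=\prod_i1/|p^{-1}(i)|!\le1$.
\item[ii.] A \emph{clan} with genealogy $p$ consists of particles $x_1,\dots,x_k$ and marks $t_2,\dots,t_k\in[0,1]$, where $t_j$ is attached to the edge $\{p(j),j\}$.
\item[iii.] For $i\ne j$, $t_{ij}$ is the smallest mark on the path from $i$ to $j$. We set $t_{ii}=1$.
\end{enumerate}
\end{defi}

In the language of \cite{FFG,FGS}, $x_j$ is a first generation ancestor of $x_{p(j)}$. For $t\in[0,1]$ put
$$\chi_t=1-t(1-\chi),\qquad f_t=-(1-\chi+\chi_t\psi).$$
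Then $0\le\chi_t\le1$ and $|f_t|\le a\le1+B$. The \emph{repulsion factor} and the \emph{energy factor} of a clan are
$$
R=\prod_{i<j,\ i\ne p(j)}\chi_{t_{ij}}(x_i,x_j),\qquad
E=\prod_{i<j}e^{-t_{ij}\psi(x_i,x_j)} .
$$

\begin{lema}\label{lem:tree}
We have $b_k=k^{-1}\sum_pw_pT_p$, where the sum runs over the genealogies of size $k$ and
\begin{equation}\label{eq:T}
T_p=\int_{X^k}\int_{[0,1]^{k-1}}R\,E\prod_{j=2}^kf_{t_j}(x_{p(j)},x_j)\,dt\,d\nu^k .
\end{equation}
\end{lema}

\begin{proof}
The forest formula \cite{BK,AR} states the following. If $\mathcal F$ is a smooth function of variables in $[0,1]$ indexed by the pairs in $[m]$, then
$$
\mathcal F(1,\dots,1)=\sum_{\text{forests }\mathcal T\text{ on }[m]}\ \int_{[0,1]^{\mathcal T}}
\Bigl(\prod_{e\in\mathcal T}\partial_e\Bigr)\mathcal F\bigl((t_{ij})\bigr)\,dt .
$$
Here $t_{ij}$ is the smallest mark on the path from $i$ to $j$ in $\mathcal T$, and is zero if there is no such path.

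Apply this to $\mathcal F(s)=\prod_{i<j}\zeta_{s_{ij}}(x_i,x_j)$, where $\zeta_t=\chi_te^{-t\psi}$. We have $\zeta_1=\zeta$ and $\partial_t\zeta_t=f_te^{-t\psi}$. Since $\zeta_0=1$, each term factorizes over the components of the forest. By the exponential formula, $k!\,b_k$ is the sum, over all labeled trees on $[k]$, of the corresponding integrals \eqref{eq:T}.

Renumber the vertices of a labeled tree in breadth-first order from vertex $1$, listing the new neighbors of each vertex by increasing label. This does not change the integral, and it produces a genealogy. Each $p$ arises from exactly $(k-1)!\,w_p$ labeled trees.
\end{proof}

The next inequality controls the attraction.

\begin{lema}\label{lem:psd}
For every clan, every $J\subseteq[k]$ and every $u\in[k]$,
$$
\sum_{i,j\in J}t_{ij}\,\psi(x_i,x_j)\ \ge\ \sum_{i,j\in J}\min(t_{iu},t_{ju})\,\psi(x_i,x_j)\ \ge\ 0 .
$$
In particular, $E\le e^{Bk/2}$.
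\end{lema}

\begin{proof}
For $s\in[0,1]$, the relation $t_{ij}\ge s$ is an equivalence relation on $[k]$. For a class $K$, the number $Q(K)=\sum_{i,j\in K\cap J}\psi(x_i,x_j)$ is nonnegative. The left-hand side equals $\int_0^1\sum_KQ(K)\,ds$, and the middle term is the contribution of the class of $u$. For the last assertion, take $J=[k]$ and remove the diagonal terms.
\end{proof}

Integrating out $x_k,\dots,x_1$ in this order gives $|b_k|\le N(4\alpha e^B)^k$. Consequently
\begin{equation}\label{eq:disc}
Z(z)\ne0\qquad\text{for }|z|<(4\alpha e^B)^{-1}.
\end{equation}

We now quantify the stability of finite clans under discretization.

\begin{lema}\label{lem:stab}
Let $b_k'$ be the Mayer coefficients of a discretization of class $(\alpha,B)$ and error $\eta$. Then $|b_k-b_k'|\le C^k\eta$.
\end{lema}

\begin{proof}
We have $b_1=b_1'$, so let $k\ge2$. Pull $\chi'$ and $\psi'$ back to $X$ by $D$, which does not change $b_k'$. Put $\Gamma=|\chi-\chi'|+|\psi-\psi'|$. Then $|f_t-f_t'|\le(1+B)\Gamma$. Also $|E-E'|\le\max(E,E')\,|\log E-\log E'|$, so Lemma~\ref{lem:psd} gives
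$$|RE-R'E'|\le e^{Bk/2}\sum_{i<j}\Gamma(x_i,x_j).$$

Telescope the difference of the integrands in \eqref{eq:T}. In a term containing a factor $\Gamma(x_i,x_j)$ from the last display, bound the factor of the edge $\{p(j),j\}$ by $1+B$. The remaining edges, together with $\{i,j\}$, again form a tree, because $i<j$.

We obtain at most $k^2$ terms. Each is at most $(1+B)e^{Bk/2}$ times a product over the edges of a tree, with $\Gamma$ on one edge and $a$ or $a'$ on the others. Integrating from the leaves towards the distinguished edge bounds the integral of such a product by $\alpha^{k-2}\eta$. It remains to sum over $p$.
\end{proof}

\section{Proofs of Theorems \ref{thm:coeff} and \ref{thm:main} and Corollary \ref{cor:e}}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:coeff}}

Let the gas be finite. Fix a genealogy $p$ of size $k\ge2$ and a positive integer $M$. We first write $T_p$ as an expectation, and then replace the underlying law by one with few atoms.

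\subsubsection{The law of the free clan}

Put $P(x,y)=a(x,y)\nu(y)/\bar a(x)$, and $P(x,\cdot)=\delta_x$ if $\bar a(x)=0$. Draw $x_1$ from $\nu/N$ and then, for $j=2,\dots,k$, draw $x_j$ from $P(x_{p(j)},\cdot)$. With the convention $0/0=0$, define
$$
W_j=\frac{\bar a(x_{p(j)})}{\alpha}\cdot\frac{f_{t_j}(x_{p(j)},x_j)}{a(x_{p(j)},x_j)}\in[-1,1],
\qquad F=R\,E\prod_{j=2}^kW_j .
$$
If the marks are independent and uniform on $[0,1]$, then $T_p$ is $N\alpha^{k-1}$ times the expectation of $F$.

Let $\mu$ be the law of the clan after each mark is rounded up to $\{1/M,\dots,1\}$. Rounding changes each $t_{ij}$ and each $W_j$ by at most $1/M$. By Lemma~\ref{lem:psd}, it changes $F$ by at most $k^2(1+B)e^{Bk/2}/M$. Hence
\begin{equation}\label{eq:round}
|T_p-N\alpha^{k-1}\mu(F)|\le NC^k/M .
\end{equation}

\subsubsection{Discretizing the law}

We use the following greedy form of Maurey's lemma.

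\begin{lema}\label{lem:maurey}
Let $(\Phi_h)$ be finitely many vectors in a Hilbert space, each of norm at most $A$, where $A\ge1$. Let $\pi$ be a rational probability vector and put $\bar\Phi=\sum_h\pi(h)\Phi_h$. Suppose that the inner products $\langle\Phi_h,\Phi_{h'}\rangle$ are given within $1/(8M^2)$. Then, in time polynomial in $M$ and in the input length, one can find $h_1,\dots,h_M$ such that
$$\Bigl\|\frac1M\sum_{r=1}^M\Phi_{h_r}-\bar\Phi\Bigr\|\le\frac{2A}{\sqrt M}.$$
\end{lema}

\begin{proof}
Put $Y_r=\sum_{q\le r}(\Phi_{h_q}-\bar\Phi)$. If $h_{r+1}$ were drawn from $\pi$, the mean of $\|Y_{r+1}\|^2$ would be at most $\|Y_r\|^2+A^2$.

For each candidate $h_{r+1}$, the vector $Y_{r+1}$ is a combination of the $\Phi_h$ whose coefficients have absolute sum at most $2M$. So $\|Y_{r+1}\|^2$ is known within $1/2$. Choosing the candidate with the smallest estimate ensures that $\|Y_{r+1}\|^2\le\|Y_r\|^2+A^2+1$. Therefore $\|Y_M\|^2\le2MA^2$.
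\end{proof}

\begin{prop}\label{prop:core}
In time polynomial in $S$, $k$ and $M$, one can construct a probability measure $\mu_1$ on clans, with at most $|X|M$ atoms, such that
$$|\mu(F)-\mu_1(F)|\le2k\,e^{Bk/2}/\sqrt M .$$
\end{prop}

\begin{proof}
Write $\omega_1=x_1$, and $\omega_l=(x_l,t_l)$ for $l\ge2$. For $i\le j\le k$, let $D_j(i)$ be the set of $l>j$ such that the sequence $l,p(l),p(p(l)),\dots$ first enters $[j]$ at $i$.

We construct laws $\mu_k,\dots,\mu_1$ of the following form. Under $\mu_j$, the variables $\omega_1,\dots,\omega_j$ have the same law as under $\mu$. Given them, the blocks $\omega_{D_j(i)}$ for $i\le j$ are independent, and the $i$-th block is uniform on a list $\mathcal L_j(i,x_i)$ of $M$ configurations, with repetitions allowed. For $j=k$ all blocks are empty, so $\mu_k=\mu$. The law $\mu_1$ has at most $|X|M$ atoms.

\smallskip
\emph{Step 1: separating a branch.} Suppose that $\mu_j$ is known, with $j\ge2$. Put
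$$u=p(j),\qquad I=D_{j-1}(u)=D_j(u)\cup\{j\}\cup D_j(j).$$
For $i<j$ with $i\ne u$ we have $D_{j-1}(i)=D_j(i)$, and we keep the corresponding lists. It remains to choose $\mathcal L_{j-1}(u,x)$ for each $x\in X$. If $\mu(x_u=x)=0$, any list will do.

Otherwise, condition $\mu_j$ on $x_u=x$. Since $j$ is a leaf of the tree restricted to $[j]$, the variables
$$h=\omega_I\qquad\text{and}\qquad y=\omega_{[k]\setminus I}$$
are independent. Call their laws $\pi_x$ and $\tau_x$. The law $\pi_x$ is explicit and has at most $|X|M^3$ atoms.

The set $I$ is a union of full subtrees attached at $u$. Thus $t_{ii'}$ is a function of $h$ for $i,i'\in I\cup\{u\}$, and $t_{ll'}$ is a function of $y$ for $l,l'\notin I$. Moreover,
\begin{equation}\label{eq:min}
t_{il}=\min(t_{iu},t_{ul})\qquad\text{for }i\in I,\ l\notin I .
\end{equation}

\emph{Step 2: factorizing the weight.} The kernel $\min(s,s')\,\psi(w,w')$ on the finite set $X\times\{1/M,\dots,1\}$ is a product of two positive semidefinite kernels. It therefore equals $v(w,s)\cdot v(w',s')$ for some vectors $v(w,s)$ in a Euclidean space. These vectors are used only in the analysis. Put
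$$\xi_h=\sum_{i\in I}v(x_i,t_{iu}),\qquad\xi'_y=\sum_{l\notin I}v(x_l,t_{ul}).$$
By \eqref{eq:min}, the factors of $E$ with exactly one index in $I$ multiply to $e^{-\xi_h\cdot\xi'_y}$.

For $l\notin I\cup\{u\}$, the factors of $R$ joining $l$ to $I$ multiply to $\varphi_h(x_l,t_{ul})$, where
$$\varphi_h(w,s)=\prod_{i\in I}\chi_{\min(t_{iu},s)}(x_i,w)\in[0,1].$$

We divide the remaining factors of $F$ into two groups:
\begin{itemize}
\item $F_1(h)$ is the product of the $W_i$ with $i\in I$, the factors of $R$ with both indices in $I\cup\{u\}$, and the factors of $E$ with both indices in $I$;
\item $F_2(y)$ is the product of the $W_l$ with $l\notin I$, and the factors of $R$ and $E$ with both indices outside $I$.
\end{itemize}
Set $c(h)=F_1(h)e^{|\xi_h|^2/2}$ and $c'(y)=F_2(y)e^{|\xi'_y|^2/2}$. Lemma~\ref{lem:psd}, with $J=I$ and with $J=[k]\setminus I$, gives
$$|c(h)|\le e^{B|I|/2},\qquad|c'(y)|\le e^{B(k-|I|)/2}.$$

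Let $\gamma$ be a standard Gaussian vector in the Euclidean space above, and define
$$
\Phi_h(y,\gamma)=c(h)\,e^{\mathrm i\gamma\cdot\xi_h}\prod_{l\notin I\cup\{u\}}\varphi_h(x_l,t_{ul}),
\qquad
\Psi(y,\gamma)=c'(y)\,e^{\mathrm i\gamma\cdot\xi'_y}.
$$
Since $\mathbb E_\gamma\,e^{\mathrm i\gamma\cdot\xi}=e^{-|\xi|^2/2}$, we obtain
\begin{equation}\label{eq:factor}
F(h,y)=\mathbb E_\gamma[\Phi_h\Psi],\qquad|\Phi_h|\le e^{B|I|/2},\qquad|\Psi|\le e^{B(k-|I|)/2}.
\end{equation}

\emph{Step 3: computing the inner products.} Regard the $\Phi_h$ as elements of $L^2$ of the product of $\tau_x$ with the Gaussian law. With $\vartheta=\varphi_h\varphi_{h'}$, we have
\begin{equation}\label{eq:gram}
\langle\Phi_h,\Phi_{h'}\rangle=F_1(h)F_1(h')\,e^{\xi_h\cdot\xi_{h'}}\ 
\tau_x\Bigl[\prod_{l\notin I\cup\{u\}}\vartheta(x_l,t_{ul})\Bigr].
\end{equation}
The number $\xi_h\cdot\xi_{h'}$ is an explicit sum of at most $k^2$ terms of the form $\min(s,s')\psi(w,w')$.

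The last expectation in \eqref{eq:gram} contains none of the factors of $F_2$, and for this reason it can be computed by dynamic programming. For $l<j$ with $l\ne u$, put
$$
V_l(w,s)=\vartheta(w,s)\cdot\frac1M\sum_{\omega\in\mathcal L_j(l,w)}\ \prod_{r\in D_j(l)}\vartheta\bigl(x_r,\min(s,t_{lr})\bigr),
$$
where $x_r$ and $t_{lr}$ are read from $\omega$. Put $V_u=1$. Then multiply $V_1(w,s)$ by $\nu(w)/N$.

Root the tree on $[j-1]$ at $u$, and compute from the leaves
$$
Q_l(w,s)=V_l(w,s)\prod_{l'}\Bigl(\frac1M\sum_{w',t}P_{ll'}(w,w')\,Q_{l'}\bigl(w',\min(s,t)\bigr)\Bigr).
$$
Here $l'$ runs over the neighbors of $l$ that are farther from $u$, and $t$ runs over the $M$ possible marks. The weight $P_{ll'}(w,w')$ is $P(w,w')$ if $p(l')=l$, and $P(w',w)$ otherwise. The argument $(w,s)$ stands for $(x_l,t_{ul})$ and takes at most $|X|M$ values. The required expectation equals $Q_u(x,1)/\mu(x_u=x)$. The denominator is given by the same recursion with $\vartheta=1$.

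All these numbers have polynomial bit length. Indeed, the values of $\nu/N$, $P$, $W_j$, $\psi$ and the $\chi_t$ have a common denominator of polynomial length, every product above has $O(k^2)$ such factors, and only lists of particles and marks are passed from one value of $j$ to the next. So \eqref{eq:gram} is a rational number of polynomial length, times the exponential of such a number of modulus $O(Bk^2)$. It can be evaluated within $1/(8M^2)$ in polynomial time.

\smallskip
\emph{Step 4: choosing the list.} Apply Lemma~\ref{lem:maurey} to $\pi_x$ with $A=e^{B|I|/2}$, and let $\mathcal L_{j-1}(u,x)=(h_1,\dots,h_M)$. By \eqref{eq:factor} and the Cauchy--Schwarz inequality,
$$
\bigl|\mu_{j-1}(F\mid x_u=x)-\mu_j(F\mid x_u=x)\bigr|
\le\Bigl\|\frac1M\sum_r\Phi_{h_r}-\bar\Phi\Bigr\|\,\|\Psi\|
\le\frac{2e^{Bk/2}}{\sqrt M}.
$$
The law of $x_u$ is the same under both measures. Averaging over $x$ and summing over $j$ completes the proof.
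\end{proof}

\subsubsection{Conclusion}

For each genealogy, evaluate $\mu_1(F)$ within $1/M$ by summing over its atoms. By Lemma~\ref{lem:tree}, \eqref{eq:round} and Proposition~\ref{prop:core}, this gives $b_k$ within $NC^k/\sqrt M$. The total time is $4^k$ times a polynomial in $S$, $k$ and $M$. The choice $M=\lceil(NC^k/\eta)^2\rceil$ proves Theorem~\ref{thm:coeff}. \qed

\subsection{Proof of Theorem \ref{thm:main}}

The next lemma is Barvinok's interpolation, in a form that allows errors in the coefficients.

\begin{lema}\label{lem:cont}
For each $\rho$ there are constants $r>1$ and $C_\rho\ge1$, and rationals $\gamma_{m,k}$ for $1\le k\le m$, with the following properties. The $\gamma_{m,k}$ are computable in time polynomial in $m$ and satisfy $|\gamma_{m,k}|\le C_\rho^k$. If $g$ is holomorphic on $\Omega_\rho$, with $g(0)=0$, $\operatorname{Re}g\le H$ and Taylor coefficients $g_k$ at the origin, then
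$$\Bigl|g(1)-\sum_{k=1}^m\gamma_{m,k}\,g_k\Bigr|\le C_\rho Hr^{-m}.$$
\end{lema}

\begin{proof}
By \cite[Lemma~2.2.3]{B}, there are $r>1$ and a real polynomial $\varphi$, with $\varphi(0)=0$ and $\varphi(1)=1$, that maps $\{|z|\le r\}$ into $\Omega_\rho$. After a small perturbation preserving these properties, its coefficients are rational.

Write $g\circ\varphi=\sum_{j\ge1}c_jz^j$. Carath\'eodory's inequality gives $|c_j|\le2Hr^{-j}$. Hence
$$\Bigl|g(1)-\sum_{j\le m}c_j\Bigr|\le\frac{2Hr^{-m}}{r-1}.$$
Let $\gamma_{m,k}$ be the sum of the coefficients of $\varphi^k$ of degree at most $m$. Then $\sum_{j\le m}c_j=\sum_{k\le m}\gamma_{m,k}g_k$, and $|\gamma_{m,k}|$ is at most the $k$-th power of the absolute sum of the coefficients of $\varphi$.
\end{proof}

Apply the lemma to $g=\log Z$ for the target gas. By \eqref{eq:growth}, we may take $H=2e^BN$. Choose $m=O(\log((N+2)/\eps))$ such that $C_\rho Hr^{-m}\le\eps/2$. It then suffices to know $b_1,\dots,b_m$ within
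$$\eta=\eps/(2mC_\rho^m).$$
Both $1/\eta$ and $C^m$ are bounded by fixed powers of $(N+2)/\eps$.

If the exponent in the hypothesis on the discretization is large enough, Lemma~\ref{lem:stab} gives $|b_k-b_k'|\le\eta/2$ for all $k\le m$. Theorem~\ref{thm:coeff} computes these $b_k'$ within $\eta/2$, in time polynomial in $(S+N)/\eps$. \qed

\subsection{Proof of Corollary \ref{cor:e}}

By Theorem~\ref{thm:main}, it suffices to show that the gas is $\rho$-zero-free with $\rho$ depending only on $\alpha_0$. For gases in $\R^d$ this is a theorem of Michelen and Perkins \cite{MP1}. We adapt their recursion to a finite space.

For small $\eta>0$, consider the compact convex set
$$U=\{x+iy:\ 0\le x\le2,\ |y|\le\eta\sqrt x\},$$
which contains $0$ and $1$. Put $\rho=\eta^2$ and fix $z\in\Omega_\rho$. Then $\alpha_0z=b+O(\eta^2)$ for some $b\in[0,\alpha_0]$. For $w=x+iy\in U$,
$$w':=e^{-\alpha_0zw}=e^{-bx}\bigl(1-iby+O(\eta^2)\bigr).$$
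If $\eta$ is small in terms of $\alpha_0$, then $0<\operatorname{Re}w'<2$ and
$$
\frac{|\operatorname{Im}w'|}{\sqrt{\operatorname{Re}w'}}\le\eta\,b\sqrt x\,e^{-bx/2}+O(\eta^2)
\le\eta\sqrt{\alpha_0/e}+O(\eta^2)<\eta .
$$
So $w\mapsto e^{-\alpha_0zw}$ maps $U$ into its interior.

For $\theta\in[0,1]^X$, let $Z_\theta$ be the partition function at $z$ with $\nu$ replaced by $\theta\nu$. Then
\begin{equation}\label{eq:deriv}
\frac{\partial Z_\theta}{\partial\theta(y)}=z\,\nu(y)\,Z_{\theta\chi(y,\cdot)} .
\end{equation}
Call $\theta$ \emph{good} if $Z_\theta\ne0$ and $r_\theta(y):=Z_{\theta\chi(y,\cdot)}/Z_\theta\in U$ for every $y\in X$. Let $\mathcal I$ be the set of $s\in[0,1]$ such that every $\theta\in[0,s]^X$ is good. It is an interval containing $0$.

Let $s\in\mathcal I$ and $\theta\in[0,s]^X$. Integrating the logarithmic derivative along the segment from $0$ to $\theta$ gives $|Z_\theta|\ge e^{-3|z|N}$. By continuity, $\mathcal I$ is therefore closed.

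Next fix $x\in X$ and integrate along $\theta_t=\theta\chi_t(x,\cdot)$, which stays in $[0,s]^X$. By \eqref{eq:deriv},
$$
r_\theta(x)=\exp\Bigl(-z\int_0^1\sum_y\nu(y)\,\theta(y)\bigl(1-\chi(x,y)\bigr)\,r_{\theta_t}(y)\,dt\Bigr).
$$
The weights in the sum are nonnegative and total at most $\alpha_0$. Since $U$ is convex and contains $0$, we have $r_\theta(x)=e^{-\alpha_0zw}$ for some $w\in U$. Thus $r_\theta(x)$ lies in the interior of $U$. By compactness of $[0,s]^X$, the set $\mathcal I$ is also open in $[0,1]$.

It follows that $1\in\mathcal I$, and so $Z(z)\ne0$. \qed

\end{document}
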